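\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in, bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Subgraph-Intersecting Families of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of graphs on $\{1,\ldots,n\}$ is \emph{$\Gamma$-intersecting} if any two of its members share a copy of $\Gamma$. When $\Gamma$ has $v$ vertices and $m$ edges, the graphs containing one fixed copy form such a family of density $2^{-m}$. We prove that for every $\Gamma$ and every $n\ge v$ the maximum density is $2^{-m+O(v\log v)}$, and that this error term is best possible in general. We also show that fixing a copy is exactly and uniquely optimal for almost all graphs $\Gamma$, and for $K_{s,t}$ whenever $2\le s\le t\le 2^{cs}$. The latter range is sharp up to the absolute constant $c$.
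\end{abstract}

\section{Introduction}
Many results in extremal set theory say that the best way to make sets intersect is to put a common part in all of them. The prototype is the following.

\begin{theorem}[Erd\H{o}s--Ko--Rado \cite{ekr}]
For $n\ge 2k$, no family of pairwise intersecting $k$-subsets of $[n]=\{1,\ldots,n\}$ is larger than the family of all $k$-subsets through a given point.
\end{theorem}

\noindent Simonovits and S\'os, and then Chung, Graham, Frankl, and Shearer \cite{cgfs}, asked how far this persists when the intersections must contain a prescribed structure. We consider the case in which that structure is a fixed graph.

Let $\Gamma$ be a graph with $v$ vertices, $m\ge1$ edges, and no isolated vertices. A family $\F$ of graphs on $[n]$ is \emph{$\Gamma$-intersecting} if $G\cap G'$ contains a copy of $\Gamma$ for all $G,G'\in\F$. The \emph{density} of $\F$ is $|\F|2^{-\binom n2}$. For $n\ge v$, let $\mu(\Gamma,n)$ be the largest density of a $\Gamma$-intersecting family. It is non-decreasing in $n$, and we write $\mu(\Gamma)$ for its limit. The family of all graphs containing one fixed copy of $\Gamma$ will be called \emph{canonical}. It shows that
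\[
\mu(\Gamma,n)\ge 2^{-m}.
\]

\noindent\textbf{Question A:} How close to optimal are the canonical families, and when are they exactly optimal?
\medskip

The exact results so far concern cliques. Ellis, Filmus, and Friedgut \cite{eff} proved the Simonovits--S\'os conjecture that $\mu(K_3)=1/8$, and they conjectured that canonical families are optimal for every $K_t$. This was confirmed for $t=4$ by Berger and Zhao \cite{bz}, for $t=5$ by Mani and Zhang (see \cite{fh}), and recently for all large $t$ by Fang and Huang \cite{fh}. These proofs are all Fourier analytic. For general $\Gamma$, the entropy method of \cite{cgfs} gives $\mu(\Gamma)\le 2^{1-\chi(\Gamma)}$ (see \cite{source,sason}). For a typical graph this is $2^{-\Theta(v/\log v)}$, while the lower bound is about $2^{-v^2/4}$.

Bipartite graphs have been harder. Star forests have $\mu=1/2$ \cite{as}. Canonical families were also beaten for the three-edge path $P_3$ by Christofides (see \cite{ellis}), and for very unbalanced $K_{s,t}$ by Balogh and Linz \cite{bl}. In 2019, Berger et al.\ \cite{source} pointed out that no bipartite graph was known to have $\mu<1/2$. Gillott \cite{gillott} has since proved that $\mu(C_4)<1/2$ and that $\mu(K_{3,t})\le t^{-\Omega(1)}$, and Han and Wang (see \cite{fh,knst}) have proved that $\mu(P_3)<1/2$.

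Our first result, proved in Section \ref{section:fixed}, applies to every graph. Throughout, $\lg=\log_2$, and $C$ denotes a sufficiently large absolute constant, which may differ between statements.

\begin{theorem}\label{all}
For every $\Gamma$ and all $n\ge v$, we have $2^{-m}\le\mu(\Gamma,n)\le v^{Cv}\,2^{-m}$.
\end{theorem}

\noindent Thus $\mu(\Gamma)=2^{-(1-o(1))m}$ whenever the average degree is much larger than $\lg v$. The factor $v^{Cv}$ is best possible apart from the value of $C$.

Our main result, proved in Section \ref{section:rigid}, removes this factor for most graphs. Call $\Gamma$ \emph{$d$-rigid} if for any two copies $A,B$ of $\Gamma$ in a complete graph there is a map $\psi:V(A)\to V(B)$ that preserves adjacency and non-adjacency and moves at most $|A\triangle B|/d$ vertices. Here $A\triangle B$ is the symmetric difference of the edge sets. The map $\psi$ may be an isomorphism, but it need not be injective. Two families are \emph{cross-$\Gamma$-intersecting} if each member of one shares a copy of $\Gamma$ with each member of the other.

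\begin{theorem}\label{rigid}
Suppose $\Gamma$ is $d$-rigid with $d\ge C\lg v$, and let $n\ge v$. If $\F$ and $\F'$ are cross-$\Gamma$-intersecting families on $[n]$, then the product of their densities is at most $4^{-m}$, with equality only if they are the same canonical family.
\end{theorem}

\begin{corollary}\label{examples}
In each of the following cases, for all $n\ge v$ we have $\mu(\Gamma,n)=2^{-m}$, and only the canonical families attain this density:
\begin{itemize}
\item[(a)] $\Gamma=K_{s,t}$, where $2\le s\le t\le 2^{s/C}$;
\item[(b)] with probability tending to $1$ as $v\to\infty$, the random graph $\Gamma=G(v,p)$, where $C(\lg v)/v\le p\le 1/2$.
\end{itemize}
\end{corollary}

\noindent Taking $p=1/2$ answers Question A exactly for almost all graphs. To our knowledge, (a) gives the first exact values of $\mu$ for bipartite graphs other than star forests. Its conclusion is false for $t\ge2^s$, so the logarithm in Theorem \ref{rigid} is needed. Since $K_t$ is $(t-1)$-rigid, the theorem of Fang and Huang is also a special case of Theorem \ref{rigid}.

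In Section \ref{section:unions} we improve Theorem \ref{all} for graphs with many symmetries.

\begin{theorem}\label{symmetric}
Let $q\ge2$. Suppose some group of automorphisms of $\Gamma$ has at most $q$ orbits on vertices and fixes every vertex of degree greater than $q$. Then $\mu(\Gamma)\le q^{Cv}\,2^{-m}$.
\end{theorem}

\noindent This gives $\mu(K_{s,t})=2^{-st+O(t\lg s)}$ for all $2\le s\le t$, and $\mu(\Gamma)=2^{-(1-o(1))m}$ for vertex-transitive graphs whose degree tends to infinity, however slowly. It also bears on a question from \cite{source} about disjoint unions, which we answer in the same section.

The proofs sample two members of a family one edge at a time, coupled so that they overlap little. Sequential couplings controlled by entropy go back to Marton \cite{marton}. Gillott \cite{gillott} introduced adaptive exposure with an $\ell_2$ bound to intersection problems, and the device of locating a vertex by its likeliest edge appears in his bound for $K_{3,t}$. Kupavskii, Noskov, Sokolov, and Terekhov \cite{knst} refined his process to obtain the bound $32\cdot2^{-k}$ for families intersecting in a $k$-term progression. Our main new tool is Lemma \ref{main}, which bounds the size of a family by the cost of describing the common subgraph given just one of the two members.

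\section{Random intersections}\label{section:coupling}
We identify a graph on $[n]$ with its edge set and write $\one_A$ for the indicator vector of $A$. Norms are Euclidean, entropy $\Ent$ is measured in bits, and implied constants are absolute.

Fix an order on the pairs $e\in\binom{[n]}2$. For a non-empty family $\F$ and $G\in\F$, consider the members of $\F$ that agree with $G$ on all pairs before $e$, and let $p_e$ be the proportion of them that contain $e$. The \emph{bias vector} $a=a^{\F}(G)$ has entries $a_e=\max(2p_e-1,0)$. The \emph{deficit} of $\F$ is $L=\binom n2-\lg|\F|$, so that $\F$ has density $2^{-L}$.

Put $\kappa(p)=p\lg(2p)+(1-p)\lg(2-2p)$. By Pinsker's inequality, the relative entropy between Bernoulli laws with means $p$ and $p^*$ is at least $2(p-p^*)^2$. In particular $\kappa(p_e)\ge a_e^2/2$. For $G$ uniform in $\F$, the chain rule gives
\begin{equation}\label{energy}
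L=\E\sum_e\kappa(p_e)\ge\tfrac12\E\|a\|^2 .
\end{equation}
In the same way, if $G$ is uniform in a non-empty subfamily $\G\subseteq\F$, then
\begin{equation}\label{subfamily}
\E\|a^{\G}(G)-a^{\F}(G)\|^2\le2\lg(|\F|/|\G|).
\end{equation}

Now take two non-empty families $\F$ and $\F'$, and use primes for quantities belonging to $\F'$. We generate $X\in\F$ and $X'\in\F'$ together, one pair at a time. Set $\delta=1/625$ and
\[
Z=\{e:a_e>\delta\},\qquad Z'=\{e:a'_e>\delta\}.
\]
When we reach $e$, the numbers $p_e$ and $p'_e$ are already determined. We put $e$ in $X$ with probability $p_e$ and in $X'$ with probability $p'_e$. If $e\in Z\cup Z'$, the two choices are independent. Otherwise they are coupled so that $e\in X\cap X'$ with the least possible probability, namely $\max(p_e+p'_e-1,0)\le\max(a_e,a'_e)$. Each of $X,X'$ is uniform in its family, and all random objects below are functions of $(X,X')$.

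The common edges outside $Z\cup Z'$ are covered by
\[
Y=\{e\in (X\cap X')\setminus(Z\cup Z'):a_e\ge a'_e\}
\]
and the set $Y'$ defined with the inequality reversed. Note that $a_e>0$ for $e\in Y$.

The chance that $e\in X$ depends only on the earlier part of $X$. Hence, conditional on all of $X$, the graph $X'$ is still generated one pair at a time, each step following the one-step coupling conditioned on whether $e\in X$. So, given $X$ and the part of $X'$ before $e$, a pair $e\in Z$ lies in $X'$ with probability $p'_e$. Under the same conditioning any pair lies in $Y$ with probability at most $2a_e$, because $p_e>1/2$ whenever $a_e>0$. It follows that, for every graph $S$,
\begin{equation}\label{domination}
\Pr(S\subseteq Y\mid X)\le\prod_{e\in S}2a_e .
\end{equation}

We use two standard facts about entropy. First, suppose that $W_s\ge0$ and $\E[W_s\mid X]\le1$ for each index $s$, and that $\sigma$ is a random index. Then
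\begin{equation}\label{selection}
\E\lg W_\sigma\le\Ent(\sigma\mid X).
\end{equation}
Indeed, with $\pi(s)=\Pr(\sigma=s\mid X)$, Jensen's inequality gives $\E\lg(\pi(\sigma)W_\sigma)\le\lg\E\sum_s\pi(s)W_s\le0$. Second, say that $\sigma$ is \emph{described in $\ell$ bits} given $X$ if some probability distribution depending only on $X$ gives mass at least $2^{-\ell}$ to the actual value of $\sigma$. The length $\ell$ may be random, and $\Ent(\sigma\mid X)\le\E\ell$. When a description is given in stages, the lengths add.

A random graph $A\subseteq X\cap X'$ has \emph{cost at most $h$ given $X$} if
\begin{itemize}
\item[(i)] $\Ent(A\cap Z\mid X)\le h$, and
\item[(ii)] there are random graphs $T\subseteq P\subseteq A$, with $T\subseteq Y$, such that
\[
\E|(A\cap Y)\setminus T|+\Ent(P\mid X)\le h+\tfrac12\E\sum_{e\in T}\lg(1/a_e).
\]
\end{itemize}
Cost given $X'$ is defined symmetrically. The last term in (ii) lets unlikely edges pay for their own description, which is what makes our bounds independent of $n$.

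\begin{lemma}\label{main}
If $A\subseteq X\cap X'$ has cost at most $h$ given $X$ and also given $X'$, then
\[
\E\left[|A|+\tfrac14\|a'-\one_A\|^2\right]\le L'+17h,
\]
and the same holds with $a,L$ in place of $a',L'$.
\end{lemma}

\begin{proof}
We apply \eqref{selection} three times. Let $f_e$ equal $p'_e$ if $e\in X'$ and $1-p'_e$ otherwise.

For $S\subseteq Z$, the variable $\one[S\subseteq X']\prod_{e\in S}f_e^{-1}$ has mean at most $1$ given $X$. Taking $S=A\cap Z$ and using (i), we get $\E\sum_{e\in A\cap Z}\lg(1/p'_e)\le h$. Every term is non-negative, and the terms with $e\notin Z'$ are at least $\lg(2/(1+\delta))>1/2$. Therefore
\begin{equation}\label{onesided}
\E|(A\cap Z)\setminus Z'|\le2h.
\end{equation}

Next, for each graph $Q$ consider
\[
2^{-|Q\setminus Z|/4}\sum_{S\subseteq Q\cap Y}\ \prod_{e\in S}2a_e^{-1/2}.
\]
By \eqref{domination}, its mean given $X$ is at most $\prod_{e\in Q\setminus Z}2^{-1/4}(1+4\sqrt{a_e})\le1$. We take $Q=P$ and keep only the term $S=T$, obtaining
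\[
\E\Big[|T|+\tfrac12\sum_{e\in T}\lg(1/a_e)-\tfrac14|P\setminus Z|\Big]\le\Ent(P\mid X).
\]
By (ii), this gives
\begin{equation}\label{light}
\E|A\cap Y|\le\tfrac14\E|A\setminus Z|+h.
\end{equation}
Put $u=\E|A\setminus(Z\cap Z')|$. Every edge counted here lies in $Z\setminus Z'$, $Z'\setminus Z$, $Y$, or $Y'$. Adding \eqref{onesided}, \eqref{light}, and their symmetric versions gives $u\le u/2+6h$. Hence $u\le12h$.

Finally, for $S\subseteq Z$ consider
\[
\one[S\subseteq X']\;2^{|S|/2}\prod_{e\in Z}(2f_e)^{-1/2}\,2^{(a'_e-\one_S(e))^2/8},
\]
regarded as a product with one factor for each $e\in Z$. Given $X$ and the part of $X'$ before $e$, the factor for $e\in S$ has mean
\[
\sqrt{p'_e}\;2^{(1-a'_e)^2/8}\le\exp\big(-(1-a'_e)/4\big)\,2^{(1-a'_e)^2/8}\le1.
\]
With $z=2p'_e-1$, the factor for $e\in Z\setminus S$ has mean
\[
\tfrac12\big(\sqrt{1+z}+\sqrt{1-z}\big)\,2^{(a'_e)^2/8}\le(1-z^2/8)\,2^{z^2/8}\le1.
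\]
So \eqref{selection} applies with $S=A\cap Z$. Since $\lg(2f_e)$ has conditional mean $\kappa(p'_e)$ for $e\in Z$, we obtain
\[
\E\Big[|A\cap Z|+\tfrac14\sum_{e\in Z}(a'_e-\one_A(e))^2\Big]\le\E\sum_{e\in Z}\kappa(p'_e)+2h.
\]
For the other pairs we use $(a'_e-\one_A(e))^2\le\one_A(e)+2\kappa(p'_e)$, which gives
\[
\E\Big[|A\setminus Z|+\tfrac14\sum_{e\notin Z}(a'_e-\one_A(e))^2\Big]\le\E\sum_{e\notin Z}\kappa(p'_e)+\tfrac54u.
\]
The lemma follows by adding the last two inequalities and using \eqref{energy}.
\end{proof}

\section{Containing a fixed subgraph}\label{section:fixed}
A \emph{template} for a graph $A$ is obtained by choosing $k$ of its vertices, called \emph{free}, and replacing their labels by symbols $*_1,\ldots,*_k$.

\begin{lemma}\label{template}
Let $A\subseteq X\cap X'$, and let $\sigma$ be a template for $A$ with $k$ free vertices, where $A$, $\sigma$, and $k$ may all be random. Then the cost of $A$ given $X$ is at most
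\[
\Ent(\sigma\mid X)+O\big(\E[k\lg(2+\|a\|^2)]\big).
\]
\end{lemma}

\begin{proof}
For $w\in[n]$ put $r_w=\max_{e\ni w}a_e^2$, so that $\sum_wr_w\le2\|a\|^2$. Given $X$ and $\sigma$, we either skip or name each free vertex. We use the distribution that gives relative weight $1$ to skipping and $r_w$ to the label $w$. If $D$ is the set of named vertices, this takes at most
\[
k\lg(1+2\|a\|^2)+\sum_{w\in D}\lg(1/r_w)
\]
bits. It determines the graph $P$ obtained from $A$ by deleting the skipped vertices.

For (i), name exactly those free vertices that meet an edge of $Z$. Each has $r_w>\delta^2$, and $A\cap Z=P\cap Z$.

For (ii), start with $A\cap Y$, and repeatedly delete and skip any free vertex whose current degree is less than $8$. Let $T$ be the remaining graph, and name the remaining free vertices. At most $7k$ edges are lost, and $T\subseteq P$. Since $r_w\ge a_e^2$ whenever $w\in e$,
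\begin{equation}\label{charge}
\sum_{w\in D}\lg(1/r_w)\le\sum_{w\in D}\frac18\sum_{e\in T,\ e\ni w}\lg(1/a_e^2)\le\frac12\sum_{e\in T}\lg(1/a_e),
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Let $\F=\F'$ be a largest $\Gamma$-intersecting family, so that $L\le m$. Choose a copy $A\subseteq X\cap X'$ of $\Gamma$ and make all its vertices free. We can number them so that the template is constant. By Lemma \ref{template}, Jensen's inequality, and \eqref{energy}, both costs are $O(v\lg(2+2m))=O(v\lg v)$. Lemma \ref{main} now gives $m\le L+O(v\lg v)$.
\end{proof}

The error term cannot be improved in general. Let $v$ be large and even, and let $\Gamma$ be the complement of the ladder with $v/2$ rungs, so that $m=\binom v2-3v/2+2$. Take all graphs that induce on $[v]$ the complement of a perfect matching. A union of two perfect matchings consists of disjoint edges and even cycles, and these fit in the ladder on consecutive rungs. The family is therefore $\Gamma$-intersecting, and its density is
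\[
(v-1)!!\;2^{-\binom v2}=v^{(1/2-o(1))v}\,2^{-m}.
\]

\section{Containing a rigid subgraph}\label{section:rigid}
We now prove Theorem \ref{rigid}, so assume that $\Gamma$ is $d$-rigid with $d\ge C\lg v$. If the map in the definition of rigidity moves no vertex, then $A=B$. Hence distinct copies of $\Gamma$ differ in at least $d$ pairs. Relocating a single vertex shows that $d\le2v$.

We first show that for nearly extremal families, the bias vector almost coincides with the common copy.

\begin{lemma}\label{close}
Let $\F,\F'$ be cross-$\Gamma$-intersecting with $L+L'\le2m+13$, and choose a copy $A\subseteq X\cap X'$ of $\Gamma$. Put $\Delta=\|a-\one_A\|^2$ and $\Delta'=\|a'-\one_A\|^2$. Then $\E[\Delta+\Delta']\le400$.
\end{lemma}

\begin{proof}
Let $B$ be a copy of $\Gamma$ minimizing $\|a-\one_B\|$, chosen as a function of $X$. The triangle inequality gives $|A\triangle B|\le4\Delta$. So the map $\psi:V(A)\to V(B)$ supplied by rigidity moves $k\le\min(v,4\Delta/d)$ vertices. Make these vertices free.

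The resulting template is determined by $B$, the $k$ vertices of $B$ that are not fixed points of $\psi$, and the values of $\psi$ at the free vertices. Spending $k+1$ bits on $k$ itself, we can describe it in $k+1+2k\lg v$ bits given $X$. Also $2+\|a\|^2\le2+m+\Delta\le v^2+\Delta$, so
\[
k\lg(2+\|a\|^2)\le2k\lg v+2\Delta/v=O(\Delta/C).
\]
The same argument applies given $X'$. By Lemma \ref{template}, both costs are at most $h=1+O(1/C)\,\E[\Delta+\Delta']$. Adding the two inequalities of Lemma \ref{main}, we find that for large $C$,
\[
\tfrac14\E[\Delta+\Delta']\le13+34h\le47+\tfrac18\E[\Delta+\Delta'].\qedhere
\]
\end{proof}

Next we show that this copy is usually the same one.

\begin{lemma}\label{stability}
If $\F,\F'$ are cross-$\Gamma$-intersecting and $L+L'\le2m+5$, then some copy of $\Gamma$ lies in at least $90\%$ of the members of each family.
\end{lemma}

\begin{proof}
Say that $G\in\F$ \emph{points to} a copy $B$ if $B\subseteq G$ and $\|a^{\F}(G)-\one_B\|\le\sqrt d/10$, and similarly for $\F'$. Since $d\ge C$ is large, Lemma \ref{close} and Markov's inequality show that with probability at least $0.99$ both $X$ and $X'$ point to $A$. Let $\pi(B)$ be the probability that this happens and $A=B$. We are done if some $\pi(B)$ is at least $0.9$.

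Otherwise the copies can be split into two classes, each of $\pi$-weight at least $0.09$. For the first class, take a single copy of weight at least $0.09$ if there is one, and a minimal set of that weight if there is not. Let $\G$ consist of the members of $\F$ that point to a copy in the first class, and $\G'$ of the members of $\F'$ that point to a copy in the second. For all $G\in\G$ and $G'\in\G'$,
\begin{equation}\label{far}
\|a^{\F}(G)-a^{\F'}(G')\|\ge\sqrt d-2\sqrt d/10.
\end{equation}

Each subfamily contains more than $2^{-4}$ of its parent, so their deficits sum to at most $2m+13$. Draw $(G,G')$ from the coupling for $\G$ and $\G'$. By Lemma \ref{close}, $\E\|a^{\G}(G)-a^{\G'}(G')\|=O(1)$. Applying \eqref{subfamily} to both subfamilies, we see that the left side of \eqref{far} also has mean $O(1)$. This is impossible for large $C$.
\end{proof}

It remains to rule out a small set of exceptional members. We do so by enlarging any such set until it contradicts Lemma \ref{stability}.

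\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose $L+L'\le2m$. Let $B$ be the copy given by Lemma \ref{stability}, and let $K$ be the set of pairs outside $B$. We measure the size of a family in units of $2^{|K|}$, so that a canonical family has size $1$. Let $\alpha$ and $\beta$ be the sizes of the parts of $\F$ that do and do not contain $B$, and define $\alpha',\beta'$ likewise. Then $\alpha,\alpha'\le1$ and $\beta,\beta'\le1/9$. We claim that
\begin{equation}\label{tradeoff}
\alpha'+2\beta\le1\qquad\text{and}\qquad\alpha+2\beta'\le1.
\end{equation}
Since $(\alpha+\beta)(\alpha'+\beta')\ge1$, the claim gives $2\le\alpha+\beta+\alpha'+\beta'\le2-\beta-\beta'$. This forces $\beta=\beta'=0$ and $\alpha=\alpha'=1$, which proves the theorem.

By symmetry, suppose that $\alpha'+2\beta>1$. Then $\beta>0$, and $j=\lfloor1/(4\beta)\rfloor$ satisfies $1/8\le j\beta\le1/4$. Put $\U=\{G\in\F:B\not\subseteq G\}$ and $\U'=\{G\in\F':B\subseteq G\}$. For independent uniform subsets $S_1,\ldots,S_j$ of $K$, let
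\[
\V=\bigcup_{i=1}^j\{G\triangle S_i:G\in\U\},\qquad \V'=\bigcap_{i=1}^j\{G\triangle S_i:G\in\U'\}.
\]
The size of $\V'$ is always at least $1-j(1-\alpha')\ge1/2$. By inclusion--exclusion, the expected size of $\V$ is at least $j\beta-\binom j2\beta^2>1/16$. Fix the $S_i$ so that $\V$ has size at least $1/16$.

Define $M(G,G')=(G\cap G')\cup(K\setminus(G\cup G'))$. Within $K$, this graph records where $G$ and $G'$ agree, so it is unchanged when both are translated by the same $S_i$. Hence
\begin{equation}\label{agree}
M(G,G')\text{ contains a copy of $\Gamma$ for all }G\in\V,\ G'\in\V'.
\end{equation}

We now apply the usual compressions (compare \cite{cgfs}). For $e\in K$, in each of the two families, replace every $G$ by $G\cup\{e\}$ unless that graph is already present. This preserves sizes and intersections with $B$. To see that it preserves \eqref{agree}, let $G,G'$ come from $G_0,G'_0$. If $G$ and $G'$ agree at $e$, then $M(G,G')\supseteq M(G_0,G'_0)$. Otherwise, say $e\notin G$. Then both $G$ and $G\cup\{e\}$ were present before. One of them, $G_1$, disagrees with $G'_0$ at $e$, and $M(G,G')=M(G_1,G'_0)$.

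Repeat until both families are closed under adding pairs from $K$. They are then cross-$\Gamma$-intersecting, because $G\cap G'=M(G\cup(K\setminus G'),G')$. Their deficits sum to at most $2m+5$, so Lemma \ref{stability} gives a copy $B_1$ lying in $90\%$ of the members of each. No member of $\V$ contains $B$, so $B_1\ne B$ and $|B_1\setminus B|\ge d/2\ge2$. The graphs containing $B\cup B_1$ therefore form a family of size at most $1/4$. But they include $90\%$ of $\V'$, which has size at least $1/2$. This contradiction proves \eqref{tradeoff}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
For (a), it suffices to show that $K_{s,t}$ is $(s/2)$-rigid when $s\le t$. Let $A,B$ be copies and put $j=|A\setminus B|=|A\triangle B|/2$. We need a map that moves at most $4j/s$ vertices. If $j\ge st/2$, any isomorphism will do. Otherwise $A$ and $B$ share at least $st/2$ edges. Since
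\[
\sum_{uw\in A}\big(\deg_{A\setminus B}(u)+\deg_{A\setminus B}(w)\big)=(s+t)j,
\]
some common edge $uw$ contributes at most $4j/s$ to this sum. The sides of $A$ are the neighborhoods $N_A(u)$ and $N_A(w)$, and the sides of $B$ are $N_B(u)$ and $N_B(w)$. Map $N_A(u)$ into $N_B(u)$, fixing their common vertices, and do the same for $w$. This moves at most $4j/s$ vertices.

For (b), we use the standard argument that random graphs are far from symmetric (see \cite{ksv}). Let $\Gamma=G(v,p)$, which with high probability has no isolated vertices. After relabeling, any two copies are $\Gamma$ and $\phi(\Gamma)$ for an injection $\phi:[v]\to[2v]$, and we take $\psi=\phi^{-1}$. At most $(2v^2)^k$ injections move exactly $k$ vertices. For each of them, at least $k(v-2)/2$ pairs $e$ have $\phi(e)\ne e$. We can select at least a third of these so that the sets $\{e,\phi(e)\}$ are disjoint. The corresponding events ``$e\in\Gamma$ and $\phi(e)\notin\Gamma$'' are independent, and each has probability at least $p/2$. By Chernoff's bound,
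\[
\Pr\big(|\phi(\Gamma)\setminus\Gamma|<kp(v-2)/24\big)\le\exp(-kp(v-2)/96).
\]
Summing over $\phi$ and $k\ge1$ shows that $\Gamma$ is $(p(v-2)/24)$-rigid with high probability.
\end{proof}

The range in (a) is limited by a construction of Balogh and Linz \cite{bl} (see also \cite{hh}). Fix a copy of $K_{s,t+2}$, and take all graphs in which at most one vertex on the larger side is missing any of its $s$ edges. This family is $K_{s,t}$-intersecting. Its density is $(1+(t+2)(2^s-1))\,2^{-s(t+2)}$, which exceeds $2^{-st}$ when $t\ge2^s$.

\section{Containing disjoint unions and other symmetric graphs}\label{section:unions}
For Theorem \ref{symmetric} we need a shorter description than Lemma \ref{template} provides. We name the vertices as an unordered set and recover their roles along a spanning forest. We will use the theorem of Nash-Williams and Tutte \cite{nw,tutte} in the following form: every $2k$-edge-connected graph has $k$ edge-disjoint spanning trees.

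\begin{proof}[Proof of Theorem \ref{symmetric}]
Call a vertex of $\Gamma$ a \emph{hub} if its degree exceeds $q$. Each hub is an orbit by itself, so there are at most $q$ hubs and $m\le2qv$. Let $\F=\F'$ be a largest $\Gamma$-intersecting family on $[n]$. By \eqref{energy}, $\E\|a\|^2\le2m\le4qv$.

Choose an embedding $\iota$ of $\Gamma$ in $X\cap X'$, and call the images of hubs hubs as well. Delete from this copy every non-hub $w$ with $\sum_{e\ni w}(a_e^2+(a'_e)^2)>q^2$, and let $A$ be what remains. On average at most $16v/q$ vertices are deleted, each of degree at most $q$, so $\E|A|\ge m-16v$. By Lemma \ref{main} and symmetry, it suffices to show that $A$ has cost $O(v\lg q)$ given $X$.

Let $D$ be a set of vertices of $A$, and let $\Phi\subseteq A$ be a rooted forest spanning the non-hubs of $D$. Let $P$ consist of the edges of $A$ inside $D$ that either meet a hub or have both ends in the same tree of $\Phi$. With $r_w$ as in Lemma \ref{template}, we describe $P$ in three stages.
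\begin{enumerate}
\item Describe $D$ using the distribution that includes each $w\in[n]$ independently with probability $r_w/(q+r_w)$. This gives $D$ mass at least $q^{-v}\exp(-2\|a\|^2/q)\prod_{w\in D}r_w$. Then give the orbit of $\iota^{-1}(w)$ for each $w\in D$, in at most $v\lg q$ bits in total. This identifies the hubs in $D$ and their preimages.
\item For each non-hub $w\in D$, give its parent in $\Phi$. Use relative weight $a_{uw}^2$ for the parent $u$ and weight $1$ for having no parent. These weights sum to at most $1+q^2$.
\item For each tree, take an element $g$ of the group that sends the preimage of its root to a predetermined representative of that orbit. Working down from the root, give $g\iota^{-1}(w)$ for each other vertex $w$ of the tree. It is one of at most $q$ neighbors of the value at the parent, so this takes $\lg q$ bits per vertex.
\end{enumerate}
Since each $g$ is an automorphism fixing the hubs, these data determine $P$. The total length is at most
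\begin{equation}\label{length}
O\big(v\lg q+\|a\|^2/q\big)+\sum_{w\in D}\lg(1/r_w)+\sum_{e\in\Phi}\lg(1/a_e^2),
\end{equation}
and the first term has mean $O(v\lg q)$.

For (i), let $D$ be the set of vertices meeting $A\cap Z$, and let $\Phi$ be a maximal forest in $A\cap Z$ on the non-hubs of $D$. Then $P\cap Z=A\cap Z$, and both sums in \eqref{length} are $O(v)$.

For (ii), start with $A\cap Y$ and perform the following deletions for as long as possible. If a vertex has degree between $1$ and $15$, delete its edges. If a component of the graph induced on the non-hubs has an edge cut of size at most $15$, delete that cut. Each kind of step occurs at most $v$ times, so at most $30v$ edges are lost. Let $T$ be the remaining graph and $D$ its set of non-isolated vertices. Since all degrees in $D$ are at least $16$, the calculation in \eqref{charge} bounds the first sum in \eqref{length} by $\frac14\sum_{e\in T}\lg(1/a_e)$.

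Every non-trivial component of $T$ on the non-hubs is $16$-edge-connected, and so has eight edge-disjoint spanning trees. Form $\Phi$ by taking from each component the tree that minimizes $\sum_e\lg(1/a_e^2)$. Then the second sum in \eqref{length} is also at most $\frac14\sum_{e\in T}\lg(1/a_e)$. As $T\subseteq P$, condition (ii) follows.
\end{proof}

Let $\Gamma_t$ be the union of $t$ vertex-disjoint copies of $\Gamma$. Berger et al.\ \cite{source} showed that $\lim_t\mu(\Gamma_t)^{1/t}$ exists and is at least $\mu(\Gamma)/(1-\mu(\Gamma))$, and they asked whether this is optimal. Theorem \ref{symmetric}, applied to the group permuting the copies, shows that it is always optimal up to a factor $v^{Cv}$:
\[
2^{-m}\le\frac{\mu(\Gamma)}{1-\mu(\Gamma)}\le\lim_{t\to\infty}\mu(\Gamma_t)^{1/t}\le v^{Cv}\,2^{-m}.
\]

However, it is not always exact. Let $\Gamma$ be a forest, and take all graphs on $[n]$ with at least $\frac12\binom n2+vn$ edges and maximum degree at most $n/2+n^{2/3}$. By the central limit theorem and Chernoff's bound, the density of this family tends to a positive constant depending only on $v$. Fix $t$ and let $n$ be large. After any $s\le vt$ vertices are deleted, each member still has at least $\frac12\binom{n-s}2+vn-o(n)$ edges. So any two members share at least $vn$ edges on the remaining vertices. These edges contain a subgraph of minimum degree at least $v$, and hence a copy of $\Gamma$. Choosing copies one at a time shows that the family is $\Gamma_t$-intersecting.

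Thus $\inf_t\mu(\Gamma_t)>0$ for every forest, and the limit above is $1$. Since $\mu(P_3)<1/2$ by the theorem of Han and Wang, the answer to the question in \cite{source} is negative for $\Gamma=P_3$.

\section{Conclusion}\label{section:conclusion}
The main case of Question A left open is that of sparse graphs. Does $\mu(\Gamma)=2^{-(1-o(1))m}$ hold whenever the average degree tends to infinity? Theorems \ref{all} and \ref{symmetric} give this under an additional assumption on the degree or on the symmetries, and the example of forests shows that some condition on the degree is needed. For trees our bounds say nothing. We do not even know whether $\mu(P_k)$ tends to $0$ as the length $k$ of the path grows.

We have made no attempt to optimize constants, and Theorem \ref{rigid} does not reach small graphs such as $C_4$. It would be interesting to find, for each $s$, the least $t\ge s$ for which the canonical $K_{s,t}$-intersecting families are not optimal. For large $s$ we have shown that it is $2^{\Theta(s)}$.

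Finally, the question on disjoint unions remains natural for dense graphs. If $\Gamma$ satisfies the hypothesis of Theorem \ref{rigid}, is $\lim_t\mu(\Gamma_t)^{1/t}$ equal to $1/(2^m-1)$?

\end{document}
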